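\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Expanders and holonomy groupoids]{The absence of expanders in Hausdorff holonomy groupoids and diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper proves that no expander embeds, even weakly, in the holonomy covers of a compact $C^2$ foliated manifold with Hausdorff holonomy groupoid, or in a group of $C^2$ diffeomorphisms of a closed manifold. It follows that such foliations have no rank one ghost projections, and that every $C^2$ action of Gromov's random groups on a closed manifold has finite image.
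\end{abstract}

\maketitle

\section{Introduction}

Connes's conjecture for a smooth groupoid $G$ (\cite[Chapter II]{Connes}) predicts that the K-theory of $C^*_{red}(G)$ is accounted for by the indices of invariant elliptic families on proper $G$-manifolds. Paterson (\cite{Paterson}) constructed these indices for all Hausdorff continuous family groupoids, and closed his paper by pointing to the work of Tu (\cite{Tu1,Tu2}) on the Baum--Connes map which they define. The case from which the subject started (\cite{BC}) is that of the holonomy groupoid of a foliation.

Higson, Lafforgue and Skandalis (\cite{HLS}) showed that the conjecture is false for groupoids in general. Their foliations have non-Hausdorff holonomy groupoids, and so lie outside the setting of \cite{Paterson}. Their examples with Hausdorff \'etale groupoids, with metric spaces and with group actions rest on \emph{expanders}. A spectral gap produces a ``ghost'' projection, which has rank one on each of a sequence of orbits although its matrix entries tend to zero. It is then natural to try to disprove the conjecture for smooth Hausdorff foliations by placing an expander in the holonomy groupoid, for instance by letting one of Gromov's groups containing an expander (\cite{Gromov,Osajda}) act on a manifold. For foliated \emph{spaces}, expanders are easily placed in this way (\S 6).

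In this paper we show that for foliated \emph{manifolds} this cannot be done, in any dimension or codimension. We prove that \emph{if a compact $C^2$ foliated manifold has Hausdorff holonomy groupoid, then no expander sequence embeds weakly in the holonomy covers of its leaves} (Theorem~\ref{th:fol}). We also prove that \emph{no expander sequence embeds weakly in a finitely generated group of $C^2$ diffeomorphisms of a closed manifold} (Theorem~\ref{th:group}). No invariant measure or transverse structure is assumed, and in the second theorem there is no Hausdorff hypothesis. One consequence is that rank one ghost projections do not occur (Corollary~\ref{cor:ghost}). Another is that, almost surely, \emph{every $C^2$ action of Gromov's random group on a closed manifold has finite image} (Corollary~\ref{cor:random}). We do not decide the Baum--Connes conjecture for smooth Hausdorff foliations. What is proved is that expanders cannot be used against it.

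The closest earlier results are the following. Guentner, Higson and Weinberger (\cite{GHW}) proved that countable linear groups embed uniformly in Hilbert space, and so contain no expanders. This covers actions through linear Lie groups, and we use it at the last step. Gromov conjectured that random groups have no non-trivial smooth actions on compact manifolds (see \cite{FS}). Fisher and Silberman (\cite{FS}) proved this for smooth \emph{volume preserving} actions, using the fixed point properties of these groups (\cite{Gromov,NS}). Gong, Wu and Yu (\cite{GWY}) proved the Novikov conjecture for geometrically discrete groups of volume preserving diffeomorphisms. Without an invariant volume, the diffeomorphism group no longer acts isometrically on the $L^2$-spaces of metrics used in these papers, and we proceed differently.

Section 2 contains the definitions, and shows that first derivatives are essentially bounded along an expander. In \S 3 this is improved to a bound on a transverse ball of definite size. As in the work of Fisher and Margulis (\cite{FM}), an $L^p$ spectral gap is combined with the Sobolev embedding theorem. The new difficulty is that holonomy maps are only locally defined, so that bad vertices have to be discarded while the ball grows. We deal with this by a minimization problem.

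In \S 4 we pass to a limit, which is a measure on a compact set of embeddings of the ball, and show that part of it lies on an orbit of a local Lie group. This is in the spirit of Weil's converse to Haar's theorem (\cite{Weil}), of Hrushovski's Lie models (\cite{Hrush}) and of Zimmer's theorem on discrete spectrum (\cite{Zimmer}). We use the near additivity of maps $C^1$-close to the identity, as in \cite{BM,Thurston}, and Goldbring's solution of the local form of Hilbert's fifth problem (\cite{Goldbring}). In \S 5 we return from the limit to the finite graphs and prove the theorems. Comments and examples are in \S 6.

\section{Expanders and \'etale groupoids}

It is convenient to allow weights, and to put no bound on degrees.

\begin{definition}\label{def:exp}
Let $0<\lambda\le 1$. A \emph{$\lambda$-expander} is a finite set $V$ with a symmetric probability measure $m$ on $V\times V$ whose marginal $\mu$ has full support and satisfies
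\begin{equation}\label{eq:exp}
m(E\times E^c)\ge\lambda\,\mu(E)\mu(E^c)\qquad(E\subset V).
\end{equation}
The pairs in the support of $m$ are its \emph{edges}.
\end{definition}

An expander sequence in the usual sense, with $m$ uniform on the oriented edges, is a sequence $V_n$ of $\lambda$-expanders for a fixed $\lambda$. A \emph{weak embedding} of such a sequence in a family of metric spaces is a sequence of maps $\phi_n$ from $V_n$ to members of the family with two properties. The ends of an edge go to points at uniformly bounded distance, and for every $R$,
\[ \sup_z\ \mu_n\big(\phi_n^{-1}(B(z,R))\big)\to 0 .\]

We will use three operations. The image of a $\lambda$-expander under any map is a $\lambda$-expander. A subset $W\subset V$ is given the measure $\mu|_W/\mu(W)$, and the measure on $W\times W$ obtained from $m/\mu(W)$ by adding mass on the diagonal to correct the marginal. It is a $\lambda'$-expander if
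\begin{equation}\label{eq:sub}
m\big(E\times(W\setminus E)\big)\ge\lambda'\mu(E)\quad\text{for all $E\subset W$ with $\mu(E)\le\mu(W)/2$.}
\end{equation}
Lastly, averaging $m$ with the diagonal copy of $\mu$ gives a $\lambda/2$-expander whose Markov operator $P$ is positive semidefinite. Here $P$ is the operator on $L^2(\mu)$ with $\langle PF,F'\rangle=\int F(v)F'(w)\,dm$.

The following inequality is well known (\cite{Mat}).

\begin{lemma}\label{lem:poin}
If $V$ is a $\lambda$-expander, $1\le p<\infty$ and $F:V\to\R$, then
\[ \iint|F(v)-F(w)|^p\,d\mu\,d\mu\le(8p/\lambda)^p\int|F(v)-F(w)|^p\,dm .\]
\end{lemma}
\begin{proof}
For $p=1$ the inequality holds with constant $1/\lambda$, by applying \eqref{eq:exp} to the level sets of $F$. In general, suppose that $F$ has median $0$ and apply this to $|F|^p\operatorname{sgn}F$. Writing $dF=F(v)-F(w)$, H\"older's inequality gives
\[ \|F\|_p^p\le(2p/\lambda)\,\|dF\|_{L^p(m)}\,(2\|F\|_p^p)^{1-1/p}. \]
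So $\|F\|_p\le(4p/\lambda)\|dF\|_{L^p(m)}$, and the lemma follows.
\end{proof}

For $p=2$ the lemma also holds for functions with values in a Hilbert space. It shows that $P\le1-\lambda^2/256$ on the functions of mean zero.

We now turn to groupoids. The range and source maps are $r$ and $s$, and $G_u=s^{-1}(u)$. By an \emph{\'etale groupoid of class $C^2$} we mean a locally compact \emph{Hausdorff} \'etale groupoid $G$, whose unit space $T$ is a $C^2$ manifold of dimension $q\ge1$, such that each continuous local section $\zeta$ of $s$ induces a local $C^2$ diffeomorphism $r\circ\zeta$. Each arrow $g$ thus induces a germ at $s(g)$. The groupoid is \emph{effective} if only units induce the identity germ. The Hausdorff condition is used through the following fact.

\begin{itemize}
\item[(U)] Two continuous sections of $s$ over a connected open set which agree at one point are equal.
\end{itemize}

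Indeed, they agree on a set which is open because $G$ is \'etale, and closed because $G$ is Hausdorff.

For $K\subset G$, an expander $V\subset G_u$ has \emph{steps in $K$} if $wv^{-1}\in K$ for every edge $(v,w)$. When $T$ is open in $\R^q$, we write $Dg\in GL_q(\R)$ for the derivative at $s(g)$ of the germ of $g$.

\begin{lemma}\label{lem:frame}
Let $T$ be open in $\R^q$, let $K\subset G$ be compact and let $\lambda,\eta>0$. There is a compact set $\mathcal Q\subset GL_q(\R)$ with the following property. For every $\lambda$-expander $V\subset G_u$ with steps in $K$, there is $Q\in GL_q(\R)$ such that $\mu\{v:Dv\cdot Q\in\mathcal Q\}\ge1-\eta$.
\end{lemma}
\begin{proof}
Write $Dv=k_vh_v$, with $k_v$ orthogonal and $h_v$ in the group $H$ of upper triangular matrices with positive diagonal. For an edge $(v,w)$, the element $h_wh_v^{-1}$ lies in a compact set $H_0\subset H$ depending only on $K$. Since $H$ is amenable, for any $\epsilon>0$ there is a unit vector $\xi\in C_c(H)\subset L^2(H)$ with $\|h\xi-\xi\|\le\epsilon$ for $h\in H_0$.

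Apply Lemma~\ref{lem:poin} to $F(v)=h_v^{-1}\xi$. If $\epsilon$ is small in terms of $\lambda$ and $\eta$, there is $v_0$ such that $\langle F(v),F(v_0)\rangle\ne0$ on a set of measure at least $1-\eta$. On this set, $h_vh_{v_0}^{-1}$ lies in $(\operatorname{supp}\xi)(\operatorname{supp}\xi)^{-1}$. Take $Q=h_{v_0}^{-1}$.
\end{proof}

\section{Equicontinuous families of charts}

Let $B_t$ be the open ball of radius $t$ about $0$ in $\R^q$, and let $B=B_1$. Let $\cE$ be the space of $C^1$ embeddings $\ov B\to\R^q$, with the $C^1$ topology. Its elements will be called \emph{charts}. The diffeomorphisms of $\R^q$ act on $\cE$ by composition on the left.

\begin{definition}\label{def:charted}
Let $\cC\subset\cE$ be compact, and let $S$ be a finite set of $C^1$ diffeomorphisms of $\R^q$ containing the identity. A \emph{charted expander of type $(\cC,S,\lambda)$} is a $\lambda$-expander with a chart $f_v\in\cC$ for each vertex and a \emph{label} $\sigma_{wv}\in S$ for each edge $(v,w)$, such that $f_w=\sigma_{wv}f_v$ and $\sigma_{vv}=\id$.
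\end{definition}

\begin{proposition}\label{prop:charts}
Let $G$ be an \'etale groupoid of class $C^2$ with $T$ open in $\R^q$, let $K\subset G$ be compact and let $0<\lambda\le1$. There exist $\cC$ and $S$ such that every $\lambda$-expander $V\subset G_u$ with steps in $K$ has a subset $W$ with the following properties.
\begin{itemize}
\item[(i)] $\mu(W)\ge1/2$, and $W$ is a charted expander of type $(\cC,S,\lambda/8)$ with $f_v(0)=r(v)$.
\item[(ii)] For all $v,w\in W$, the arrow $wv^{-1}$ extends to a continuous section of $s$ over $f_v(B)$ which induces $f_wf_v^{-1}$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $p=q+1$. For $0<t\le1$, and for $h\in W^{2,p}(B_t,\R^q)$ with $h(0)=0$ and $Dh(0)=I$, put $N(h)=\|D^2h\|_{L^p(B_t)}$. By Morrey's inequality, $\|Dh-I\|_\infty\le C_0N(h)$, with $C_0$ independent of $t$. Fix $n_0\le1$ with $C_0n_0\le1/10$. If $N(h),N(\psi)\le n_0$, then $h\psi^{-1}$ is defined on $B_{t'}$, where $t'=(1-C_0N(\psi))t$. By the chain rule, on this ball
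\begin{equation}\label{eq:repar}
N(h\psi^{-1})\le N(h)+C_1N(\psi),
\end{equation}
where $C_1$ depends only on $q$. Put $a=\frac14(n_0/2)^p$. We will choose a small $b>0$ depending only on $q$ and $\lambda$, and then a small $\epsilon>0$ depending only on $q,\lambda,b$.

\smallskip
\emph{Normalization.} A germ of a $C^2$ diffeomorphism extends to a $C^2$ diffeomorphism of $\R^q$. So by compactness there are a finite set $S\ni\id$ of such diffeomorphisms and a number $\rho_0>0$ as follows: each $g\in K$ extends to a section of $s$ over $B(s(g),\rho_0)$, and this section induces the restriction of an element of $S$. Let $\sigma_{wv}$ be such an element for $g=wv^{-1}$, with $\sigma_{vv}=\id$.

Apply Lemma~\ref{lem:frame} with $\eta=b$. Put $Q_v=Dv\cdot Q$ and $V_0=\{v:Q_v\in\mathcal Q\}$. For $v\in V_0$ and for edges within $V_0$, set
\[ \iota_v(y)=r(v)+\rho\,Q_vy,\qquad \tau_{wv}=\iota_w^{-1}\sigma_{wv}\iota_v .\]
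Then $\tau_{wv}(0)=0$ and $D\tau_{wv}(0)=I$. We choose $\rho>0$, independently of $V$, so small that $\iota_v(B_2)\subset B(r(v),\rho_0)$ and
\begin{equation}\label{eq:eps}
|D\tau_{wv}-I|\le\epsilon,\qquad|D^2\tau_{wv}|\le\epsilon\qquad\text{on }B_2 .
\end{equation}

\smallskip
\emph{A minimization problem.} A \emph{system} consists of a set $W\subset V_0$, a radius $t\in[0,1]$ and maps $h_v\in W^{2,p}(B_t,\R^q)$ $(v\in W)$ such that
\[ h_v(0)=0,\quad Dh_v(0)=I,\quad N(h_v)\le n_0,\quad \int_W(h_v-\id)\,d\mu=0,\]
and $h_w=\tau_{wv}h_v$ for each edge within $W$. When $t=0$ there are no maps, and we put $N=0$. Note that $h_v(B_t)\subset B_{11/10}$. Define
\[ J=\int_WN(h_v)^p\,d\mu+a\,m(W\times W^c)+\frac{a\lambda}8\,\mu(W^c)-bt .\]
There are finitely many sets $W$, and bounded sets of $W^{2,p}$ are relatively compact both weakly and in $C^1$. So some system minimizes $J$, and we fix one. The system with $W=V_0$ and $t=0$ has $J\le b$. Hence
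\begin{equation}\label{eq:small}
\int_WN(h_v)^p\,d\mu\le2b,\qquad\mu(W^c)\le\frac{16b}{a\lambda}.
\end{equation}
In particular $\mu(W)\ge2/3$ when $b$ is small.

\smallskip
\emph{Removing vertices.} Let $E\subset W$ and $W'=W\setminus E$. Suppose that $\mu(W')\ge1/3$ and that $N(h_v)\le n_0/2$ on $W'$. Let $\psi$ be the mean of the $h_v$ over $W'$. Since $D^2h_v$ has mean zero over $W$,
\[ N(\psi)\le3\int_EN(h_v)\,d\mu\le3\min\big(\mu(E),(2b)^{1/p}\big).\]
For small $b$, \eqref{eq:repar} shows that the maps $h_v\psi^{-1}$ $(v\in W')$ form a system of radius $(1-C_0N(\psi))t$. By \eqref{eq:repar}, \eqref{eq:small} and H\"older's inequality,
\[ \int_{W'}N(h_v\psi^{-1})^p\,d\mu\le\int_{W'}N(h_v)^p\,d\mu+C_2\,b^{1-1/p}N(\psi).\]
The last term, together with the change in $-bt$, is at most $C_3b^{1/2}\mu(E)$, where $C_3$ depends only on $q$. We require $C_3b^{1/2}\le a\lambda/8$. Minimality then gives
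\begin{equation}\label{eq:remove}
\int_EN(h_v)^p\,d\mu\le a\Big(m(E\times W')-m(E\times W^c)+\frac\lambda4\,\mu(E)\Big).
\end{equation}

First take $E=\{v:N(h_v)>n_0/2\}$, which has measure at most $1/3$ for small $b$, by \eqref{eq:small}. Then \eqref{eq:remove} gives $4a\mu(E)\le2a\mu(E)$. So $N(h_v)\le n_0/2$ on all of $W$.

Next take any $E\subset W$ with $\mu(E)\le\mu(W)/2$. By \eqref{eq:exp},
\[ m(E\times W')+m(E\times W^c)\ge\tfrac\lambda2\mu(E), \]
while \eqref{eq:remove} gives $m(E\times W')-m(E\times W^c)\ge-\frac\lambda4\mu(E)$. Adding these, we obtain \eqref{eq:sub} with $\lambda'=\lambda/8$. So $W$ is a $\lambda/8$-expander, and in particular it is connected.

\smallskip
\emph{Enlarging the ball.} Fix $v_0\in W$. Let $X$ be the closure of $h_{v_0}(B_t)$, with $X=\{0\}$ if $t=0$. It is compact and connected. The composition of the maps $\tau$ along a path in $W$ from $v_0$ to $v$ carries $X$ into $B_2$ at every stage. So it is defined near $X$, and in the coordinates $\iota$ it is induced by a continuous section of $s$ through $vv_0^{-1}$. By (U), its germ $\tau_v$ along $X$ is independent of the path. Thus $\tau_w=\tau_{wv}\tau_v$ near $X$ for every edge within $W$, and $h_v=\tau_vh_{v_0}$.

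The mean $\bar\tau$ of the $\tau_v$ is $C^2$ near $X$ and satisfies $\bar\tau h_{v_0}=\id$. As $h_{v_0}$ is bi-Lipschitz, $\bar\tau$ maps $X$ homeomorphically onto $\ov{B_t}$, and has invertible derivative on $X$. (When $t=0$, read $\{0\}$ for $\ov{B_t}$, and note that $D\bar\tau(0)=I$.) So $\bar\tau$ is a $C^2$ diffeomorphism from a neighborhood of $X$ onto a neighborhood of $\ov{B_t}$. The formula $h_v=\tau_v\bar\tau^{-1}$ therefore extends the $h_v$ to $C^2$ maps on a ball $B_{t'}$ with $t'>t$. If $t<1$ and $t'$ is close to $t$, they form a system.

Fix $y\in B_{t'}$, and put $F(v)=D^2h_v(y)$. Then $F$ has mean zero on $W$. Differentiating $h_w=\tau_{wv}h_v$ twice and using \eqref{eq:eps}, we get $|F(w)-F(v)|\le C\epsilon(|F(v)|+1)$ on edges. Lemma~\ref{lem:poin}, applied on $W$ to the components of $F$, gives $\|F\|_p\le C'\epsilon(\|F\|_p+1)$, where $C'$ depends only on $q$ and $\lambda$. So $\|F\|_p\le2C'\epsilon$ if $\epsilon$ is small. Integrating over $B_{t'}\setminus B_t$, we see that the first term of $J$ increases by at most $C''\epsilon^p(t'-t)$. If $C''\epsilon^p<b$, then $J$ decreases, which is impossible. Hence $t=1$.

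Put $f_v=\iota_vh_v$. We have $r(v)\in r(K)$, $Q_v\in\mathcal Q$ and $N(h_v)\le n_0$. So the $f_v$ lie in a compact subset $\cC$ of $\cE$ which is independent of $V$. This proves (i). For (ii), multiply the sections along a path from $v$ to $w$.
\end{proof}

\section{Limit measures and local Lie groups}

Throughout this section we fix a sequence $V_n$ of charted expanders of one type $(\cC,S,\lambda)$, with positive semidefinite Markov operators. Let $\mu_n$ be the law of $f_v$. For a word $\omega\in S^R$, let $m_{n,\omega}$ be the law of $f_{v_0}$ restricted to the event that the stationary trajectory $v_0,\dots,v_R$ has labels $\omega$. We also write $\omega$ for the composition of these labels, so that $f_{v_R}=\omega f_{v_0}$ on this event.

After passing to a subsequence, $\mu_n\to\mu$ and $m_{n,\omega}\to m_\omega$ weakly on $\cC$, for all $\omega$. For each $R$,
\[ \sum_{\omega\in S^R}m_\omega=\sum_{\omega\in S^R}\omega_*m_\omega=\mu .\]
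For $p=1,2$, and for bounded Borel functions $F$ on $\cC$, we have
\begin{gather}
\iint|F(f)-F(f')|^p\,d\mu\,d\mu\le C\sum_{\sigma\in S}\int|F(\sigma f)-F(f)|^p\,dm_\sigma ,\label{eq:limpoin}\\
\sum_{\omega\in S^R}\int F(f)F(\omega f)\,dm_\omega\ge\Big(\int F\,d\mu\Big)^2 .\label{eq:limpos}
\end{gather}
For continuous $F$ these are the limits of Lemma~\ref{lem:poin} and of the positivity of $P^R$. The general case follows by approximation in $L^2(\mu)$.

With $p=2$, \eqref{eq:limpoin} holds for $F$ with values in a separable Hilbert space. With $p=1$, it holds for Borel families of probability measures on a standard Borel space, with the total variation norm. To see this, sum over the cells of a finite partition, and refine the partition.

We will also use an elementary estimate. Let $\beta$ be a probability measure, let $h\ge0$ and $c>0$, and let $\beta'$ be the normalization of $h\beta$. Then
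\begin{equation}\label{eq:norm}
\|\beta'-\beta\|\le\frac2c\int|h-c|\,d\beta .
\end{equation}

Choose a dense sequence $y_1=0,y_2,\dots$ in $B$, and put $e_k(f)=(f(y_1),\dots,f(y_k))$. Note that $e_k(\sigma f)$ is obtained by applying $\sigma$ to each entry of $e_k(f)$. We show first that $\mu$ is finite dimensional.

\begin{proposition}\label{prop:finite}
There exist $k$ and a compact set $A\subset\cC$ with $\mu(A)>0$ on which $e_k$ is injective.
\end{proposition}
\begin{proof}
Let $\mu^k_f$ be the conditional measure of $\mu$ on the fiber of $e_k$ through $f$. We claim that
\begin{equation}\label{eq:cond}
\int\|\sigma_*\mu^k_f-\mu^k_{\sigma f}\|\,dm_\sigma(f)\to0\qquad(k\to\infty).
\end{equation}
Write $m_\sigma=h\mu$, where $0\le h\le1$. The conditional measures of $m_\sigma$ are the normalizations of the $h\mu^k_f$. By \eqref{eq:norm} with $c=h(f)$, the $m_\sigma$-integral of their distance from $\mu^k_f$ is at most
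\[ 2\iint|h(f')-h(f)|\,d\mu^k_f(f')\,d\mu(f). \]
This tends to $0$ by the martingale convergence theorem. The same applies to $\sigma_*m_\sigma$. Since $\sigma$ carries the conditional measures of $m_\sigma$ to those of $\sigma_*m_\sigma$, the claim follows.

For distinct charts $f,f'$, let $\nu(f,f')$ be the unit vector in $L^2(B,\R^q)$ in the direction of
\[ y\mapsto Df(y)^{-1}\big(f'(y)-f(y)\big), \]
and put $\nu(f,f)=0$. By compactness, the $C^1$ diameters of the fibers of $e_k$ in $\cC$ tend uniformly to $0$. So, uniformly for $f,f',g\in\cC$ in a common fiber, and up to errors which are $o(1)$ as $k\to\infty$:
\begin{itemize}
\item[(a)] $\nu(\sigma f,\sigma f')=\nu(f,f')$ for $\sigma\in S$;
\item[(b)] $\nu(f,f')$ is the unit vector in the direction of $Dg^{-1}f'-Dg^{-1}f$, if $f\neq f'$.
\end{itemize}
Indeed, before normalization the errors at each $y$ are $o(|f'(y)-f(y)|)$.

Put $Z_k(f)=\int\nu(f,f')\,d\mu^k_f(f')$. By (a) and \eqref{eq:cond}, the right side of \eqref{eq:limpoin} for $F=Z_k$ tends to $0$. By (b), $\nu(f,f')+\nu(f',f)=o(1)$, so that $\int Z_k\,d\mu\to0$. Hence $\int\|Z_k\|^2\,d\mu\to0$.

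Now let $f,f',f''$ have law $\mu$ and be conditionally independent in a common fiber of $e_k$. Then $3\int\|Z_k\|^2d\mu$ is the expectation of
\[ \langle\nu(f,f'),\nu(f,f'')\rangle+\langle\nu(f',f),\nu(f',f'')\rangle+\langle\nu(f'',f),\nu(f'',f')\rangle .\]
If the three charts are distinct, then by (b) this is, up to $o(1)$, the sum of the cosines of the angles of a Euclidean triangle, possibly degenerate. Such a sum is at least $1$. The expression equals $1$ if exactly two of the charts coincide, and $0$ if all three do. So the probability that $f=f'=f''$ tends to $1$. For large $k$, the set of $f$ with $\mu^k_f(\{f\})>1/2$ therefore has positive measure. The map $e_k$ is injective on this set, and we take $A$ to be a compact subset of positive measure.
\end{proof}

We fix such $k$ and $A$, and write
\[ |f-g|=\max_{i\le k}|f(y_i)-g(y_i)|,\qquad A(f,t)=\{g\in A:|f-g|\le t\}. \]
The map $e_k$ is also injective on each translate of $A$ by the group generated by $S$. The union of these translates is invariant, so by \eqref{eq:limpoin} it has full measure. Thus, up to a null set, $\cC$ is a disjoint union of Borel sets $A_1=A,A_2,\dots$, on each of which $e_k$ is injective. Put $\alpha_j=\mu|_{A_j}$.

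We need a covering inequality. For any finite measure $\alpha$ on $\cC$, any $\varphi\ge0$, $\delta>0$ and $R\ge1$,
\begin{equation}\label{eq:cover}
\int\frac{\int_{|g-f|\le R\delta}\varphi(g)\,d\alpha(g)}{\alpha\{g:|g-f|\le\delta\}}\,d\alpha(f)\le C_R\int\varphi\,d\alpha ,
\end{equation}
where $C_R$ depends only on $R$, $q$ and $k$. This follows from Fubini's theorem. A ball of radius $R\delta$ in $\R^{qk}$ is a union of $C_R$ sets of diameter at most $\delta$, and for $f$ over one of these sets the denominator is at least the measure of that set.

For small $t>0$, put
\[ D_t(f)=\{g\in\cE:\ g(y_i)\in f(B(y_i,t))\text{ for all }i\le k\}. \]
Then $\sigma D_t(f)=D_t(\sigma f)$. There is $\ell\ge1$ such that, for $f\in\cC$ and small $t$,
\begin{equation}\label{eq:ell}
\{g:|g-f|\le t/\ell\}\subset D_t(f)\subset\{g:|g-f|\le\ell t\}.
\end{equation}
For $f\in A_j$, let $\beta^t_f$ be the normalized restriction of $\alpha_j$ to $D_t(f)$. It is defined for almost all $f$.

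Choose balls $B''$ and $B'$ centered at $0$ with $y_1,\dots,y_k\in B''$, $\ov{B''}\subset B'$ and $\ov{B'}\subset B$. Let $\theta^t_f$ be the image of $\beta^t_f$ under the map
\[ g\mapsto f^{-1}g|_{\ov{B'}}\in C(\ov{B'},\R^q), \]
where $g$ is sent to an extra point if $g(\ov{B'})\not\subset f(B)$. So $\theta^t_f$ is the measure $\mu$ near $f$, as seen in the coordinates $f$. The next result says that it looks the same from almost every chart.

\begin{proposition}\label{prop:homog}
$\displaystyle\iint\|\theta^t_f-\theta^t_{f'}\|\,d\mu(f)\,d\mu(f')\to0$ as $t\to0$.
\end{proposition}
\begin{proof}
For every bounded Borel function $h$ on $A_j$,
\begin{equation}\label{eq:leb}
\iint|h(g)-h(f)|\,d\beta^t_f(g)\,d\alpha_j(f)\to0 .
\end{equation}
This is clear when $h$ is a continuous function of $e_k$. Such functions are dense in $L^1(\alpha_j)$, because $e_k$ is injective on $A_j$. The general case follows from \eqref{eq:cover} and \eqref{eq:ell}.

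Let $m'$ be the restriction of $m_\sigma$ to $A_j\cap\sigma^{-1}A_{j'}$. Then $m'\le\alpha_j$ and $\sigma_*m'\le\alpha_{j'}$. By \eqref{eq:norm} and \eqref{eq:leb}, the distance from $\beta^t_f$ to the normalized restriction of $m'$ to $D_t(f)$ tends to $0$ in $L^1(m')$. So does the distance from $\beta^t_{\sigma f}$ to the normalized restriction of $\sigma_*m'$ to $D_t(\sigma f)$. The map $\sigma$ carries the first of these restrictions to the second. Summing over $j$ and $j'$, we get
\[ \int\|\sigma_*\beta^t_f-\beta^t_{\sigma f}\|\,dm_\sigma(f)\to0 .\]
Since $(\sigma f)^{-1}(\sigma g)=f^{-1}g$, the integrand is at least $\|\theta^t_f-\theta^t_{\sigma f}\|$. Now apply \eqref{eq:limpoin} with $p=1$.
\end{proof}

We can now produce the Lie group. We use the theorem of Goldbring (\cite{Goldbring}, see also \cite{DG}) that \emph{a locally compact local group with no small subgroups is locally isomorphic to a Lie group}. By Ado's theorem, a neighborhood of the identity in such a local group has an injective local homomorphism into some $GL_d(\R)$.

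\begin{proposition}\label{prop:lie}
There exist a compact set $A''\subset A$ with $\mu(A'')>0$, an open set $\cO\subset\cE$ containing $A''$, a number $t_0>0$, and a map $\pi:\Omega\to GL_d(\R)$ with the property below. Here $\Omega$ is the set of $C^1$ diffeomorphisms $\omega$ of $\R^q$ such that $\omega A''\cap A''\ne\emptyset$.

Suppose that $f_0,\dots,f_j\in\cO\cap\cC$ and that $f_i=\omega_if_{i-1}$ with $\omega_i\in\Omega$. Then the product $\pi(\omega_j)\cdots\pi(\omega_1)$ depends only on $f_0$ and $f_j$. This product and $f_0$ together determine the restriction of $f_j$ to $B_{t_0}$.
\end{proposition}
\begin{proof}
Let $\alpha=\mu|_A$ and $R=30\ell^2$. Put $C=3C_R$, which we may assume to be at least $1$, and $\kappa=1/(5C^2)$. Let $\delta>0$ be small, and put $t=20\ell\delta$.

By Proposition~\ref{prop:homog}, there is a compact set $A'\subset A$, with $\alpha(A\setminus A')\to0$ as $\delta\to0$, such that
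\begin{equation}\label{eq:kappa}
\|\theta^t_f-\theta^t_{f'}\|\le\kappa\qquad(f,f'\in A').
\end{equation}
Apply \eqref{eq:cover} to $\varphi=1$ and to the indicator function of $A\setminus A'$. If $\delta$ is small, Markov's inequality gives a chart $o\in A$ such that, after multiplying $\alpha$ by a constant,
\begin{equation}\label{eq:o}
\alpha(A(o,\delta))=1,\qquad\alpha(A(o,R\delta))\le C,\qquad\alpha(A(o,R\delta)\setminus A')\le\kappa .
\end{equation}
Let
\[ \Sigma=\{f'f^{-1}:\ f,f'\in A'\cap A(o,10\delta)\}, \]
let $U=o(B'')$, and let $Y$ be the union of the closed balls of radius $2\delta$ about $o(y_1),\dots,o(y_k)$.

Since $e_k$ is a homeomorphism on the compact set $A$, the $C^1$ diameter of $A(o,R\delta)$ tends to $0$ with $\delta$, uniformly in $o$. So we may fix $\delta$ so small that the following hold. For $f,g\in A(o,R\delta)$ we have $\ov U\subset g(B')$ and $g(\ov{B'})\subset f(B)$. For $\gamma\in\Sigma$ we have $|D\gamma-I|\le1/100$. Finally, $U$ contains the balls of radius $100\delta$ about the $o(y_i)$. Note that each $\gamma\in\Sigma$ moves points of $Y$ by less than $25\delta$.

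\smallskip
\emph{The set $\Sigma$ almost preserves $\alpha$.} For $\gamma\in\Sigma$ and $g\in A(o,10\delta)$, write $\gamma\cdot g=g'$ if $g'\in A$ and $\gamma g=g'$ on $\ov{B'}$. There is at most one such $g'$. The statement $\gamma\cdot g\notin E$ will include the case where there is none. We claim that for Borel sets $E\subset A$,
\begin{equation}\label{eq:almost}
\alpha\{g\in A(o,10\delta):\gamma\cdot g\notin E\}\le C\big(\kappa+\alpha(A(o,R\delta)\setminus E)\big).
\end{equation}
Let $\gamma=f'f^{-1}$. By \eqref{eq:ell}, both $D_t(f)\cap A$ and $D_t(f')\cap A$ lie between $A(o,10\delta)$ and $A(o,R\delta)$. So their measures lie between $1$ and $C$. Let $E'$ be the set of maps $f'^{-1}g'|_{\ov{B'}}$ with $g'\in E\cap D_t(f')$. The complement of $E'$ has $\theta^t_{f'}$-measure at most $\alpha(A(o,R\delta)\setminus E)$. By \eqref{eq:kappa}, its $\theta^t_f$-measure exceeds this by at most $\kappa$. If $f^{-1}g|_{\ov{B'}}\in E'$, then $\gamma\cdot g\in E$. This proves \eqref{eq:almost}. In particular,
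\begin{equation}\label{eq:almost2}
\alpha\{g\in A(o,10\delta):\gamma\cdot g\notin A'\}\le2C\kappa .
\end{equation}

\smallskip
\emph{Uniqueness.} Suppose that $\gamma,\gamma'\in\Sigma$ agree on $Y$. Since $4C\kappa<1$, there is $g\in A(o,\delta)$ for which $\gamma\cdot g$ and $\gamma'\cdot g$ are both defined. These two elements of $A$ have the same image under $e_k$, so they are equal. Hence $\gamma=\gamma'$ on $g(B')$, and so on $\ov U$.

\smallskip
\emph{Products.} Put $|\gamma|=\max_i|\gamma(o(y_i))-o(y_i)|$, and let $\gamma_1,\gamma_2\in\Sigma$ with $|\gamma_1|,|\gamma_2|\le3\delta$. Apply \eqref{eq:almost} to $\gamma_2$, with $E$ the complement in $A$ of the set in \eqref{eq:almost2} for $\gamma_1$. Since $\kappa+C(\kappa+2C\kappa)<1$, there is $g\in A'\cap A(o,\delta)$ with $g'=\gamma_2\cdot g\in E$. As $|D\gamma_2-I|\le1/100$, we have $g'\in A(o,5\delta)$. So $g''=\gamma_1\cdot g'$ belongs to $A'$, and similarly to $A(o,9\delta)$. Thus $\gamma_1\gamma_2$ agrees on $\ov U$ with the element $g''g^{-1}$ of $\Sigma$.

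\smallskip
\emph{The local group.} Let $L\subset C^1(\ov U,\R^q)$ be the set of restrictions of elements of $\Sigma$. It is compact, so by uniqueness, restriction to $Y$ is a homeomorphism of $L$ onto a subset of $C(Y,\R^q)$. If $\gamma_1,\gamma_2\in L$ and $|\gamma_1|,|\gamma_2|\le3\delta$, there is a unique $\gamma_1*\gamma_2\in L$ such that
\[ (\gamma_1*\gamma_2)(z)=\gamma_1(\gamma_2z)\qquad\text{whenever }z,\gamma_2z\in\ov U .\]
Since $\Sigma$ is closed under inversion, each $\gamma\in L$ has an inverse in $L$, which is also determined by its values on $Y$. Continuity and associativity are checked on $Y$. So the relatively open set of $\gamma\in L$ with $|\gamma|,|\gamma^{-1}|<3\delta$ is a locally compact local group.

It has no non-trivial subgroups. Indeed, suppose that all the powers $\gamma^n$ are defined, and let $z\in Y$. Then $\gamma^{n+1}(z)=\gamma^n(\gamma z)$, the segment $[z,\gamma z]$ lies in $U$, and $|D\gamma^n-I|\le1/100$. Hence
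\[ \langle\gamma^{n+1}(z)-\gamma^n(z),\,\gamma z-z\rangle\ge\tfrac12|\gamma z-z|^2 .\]
As $\gamma^n(z)$ is bounded, $\gamma z=z$. So $\gamma$ is the identity.

By the theorems of Goldbring and Ado, there are $\epsilon_1>0$ and an injective map $\pi$ from a neighborhood of the identity in $L$ into $GL_d(\R)$, such that $\pi(\gamma_1*\gamma_2)=\pi(\gamma_1)\pi(\gamma_2)$ whenever $\gamma_1,\gamma_2$ belong to
\[ L_1=\{\gamma\in L:\ \sup\nolimits_Y|\gamma-\id|<\epsilon_1\}. \]

\smallskip
\emph{Conclusion.} Take a point in the support of the restriction of $\alpha$ to $A'\cap A(o,\delta)$. Recall that $y_1=0$. So there are an open neighborhood $\cO$ of this point and $t_0>0$ such that, for $f,f'\in\cO\cap\cC$,
\[ f(B_{t_0})\subset Y\subset f(B),\qquad\sup\nolimits_Y|f'f^{-1}-\id|<\epsilon_1 .\]
Let $A''$ be a compact subset of $\cO\cap A'\cap A(o,\delta)$ of positive measure. Each $\omega\in\Omega$ agrees on $\ov U$ with some $f'f^{-1}$, where $f,f'\in A''$. So $\omega|_{\ov U}\in L_1$, and we put $\pi(\omega)=\pi(\omega|_{\ov U})$.

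Given $f_i$ and $\omega_i$ as in the statement, define $\gamma_0=\id$ and $\gamma_i=\omega_i|_{\ov U}*\gamma_{i-1}$. By induction, $\gamma_i=f_if_0^{-1}$ on $Y$, and hence $\gamma_i\in L_1$. Therefore $\pi(\omega_j)\cdots\pi(\omega_1)=\pi(\gamma_j)$. By uniqueness, $\gamma_j$ depends only on $f_0$ and $f_j$. Conversely, $\pi(\gamma_j)$ determines $\gamma_j$, and $f_j=\gamma_jf_0$ on $B_{t_0}$.
\end{proof}

\section{The concentration theorems}

Proposition~\ref{prop:lie} is a statement about exact products along paths of any length, and the paths need only stay \emph{near} the limit set $A''$. This allows us to apply it to the finite graphs.

We use the theorem of Guentner, Higson and Weinberger (\cite{GHW}) in the following form. \emph{For each countable subgroup $\Lambda$ of $GL_d(\R)$ there is a map $b$ from $\Lambda$ to a Hilbert space such that $\|b(x)-b(x')\|$ is bounded when $x'x^{-1}$ ranges over a finite set, and tends to infinity as $x'x^{-1}$ leaves finite sets.}

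\begin{proposition}\label{prop:atom}
For each type $(\cC,S,\lambda)$ there is $c>0$ such that every charted expander of that type has a subset of measure at least $c$ on which the restrictions $f_v|_{B_c}$ all coincide.
\end{proposition}
\begin{proof}
Suppose not, and let $V_n$ be a counterexample for $c=1/n$. After halving $\lambda$, we may assume that the Markov operators $P_n$ are positive semidefinite. Pass to a subsequence as in \S 4. Take $A'',\cO,t_0,\Omega,\pi$ from Proposition~\ref{prop:lie}, and put $\beta=\mu(A'')$. Choose $R$ with $(1-\lambda^2/256)^R\le\beta^2/8$. Let $\Omega_R$ be the finite set consisting of the products of $R$ elements of $S$ which lie in $\Omega$, together with their inverses. Let $\Lambda$ be the group generated by $\pi(\Omega_R)$.

Form a graph on $\{v\in V_n:f_v\in\cO\}$ by joining $v$ to $w$ when $f_w=\omega f_v$ for some $\omega\in\Omega_R$. By \eqref{eq:limpos}, applied to the indicator function of $A''$,
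\[ \sum_{\omega\in S^R}m_\omega(A''\cap\omega^{-1}A'')\ge\beta^2 .\]
Only words whose products lie in $\Omega_R$ contribute to this sum, and the sets $\cO\cap\omega^{-1}\cO$ are open. So for large $n$, the two ends of a stationary trajectory of length $R$ are joined in our graph with probability at least $3\beta^2/4$.

Choose a base vertex in each component of the graph. By Proposition~\ref{prop:lie}, multiplying the elements $\pi(\omega)$ along paths from the base vertex gives a well defined map $\phi$ into $\Lambda$. If $v$ is joined to $w$, then $\phi(w)\phi(v)^{-1}\in\pi(\Omega_R)$. If $v,w$ lie in one component and $\phi(v)=\phi(w)$, then $f_v=f_w$ on $B_{t_0}$.

For $\epsilon>0$, the kernel $\chi(x,x')=\exp(-\epsilon\|b(x)-b(x')\|^2)$ on $\Lambda$ is positive definite. Choose $\epsilon$ so that $\chi\ge1/2$ when $x'x^{-1}\in\pi(\Omega_R)$. Then choose a finite set $E\subset\Lambda$ such that $\chi\le\beta^2/8$ when $x'x^{-1}\notin E$. These choices do not depend on $n$.

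There is a map $F$ from $V_n$ to the unit ball of a Hilbert space such that $\langle F(v),F(w)\rangle=\chi(\phi(v),\phi(w))$ when $v,w$ lie in one component of the graph, and $\langle F(v),F(w)\rangle=0$ otherwise. These inner products are all non-negative. So for large $n$, with integrals taken over $V_n$,
\[ \tfrac38\beta^2\le\langle P_n^RF,F\rangle\le\Big\|\int F\Big\|^2+\tfrac18\beta^2 .\]
Thus the mean of $\langle F(v),F(w)\rangle$ over independent $v,w$ is at least $\beta^2/4$. Hence, with probability at least $\beta^2/8$, the vertices $v,w$ lie in one component and $\phi(w)\phi(v)^{-1}\in E$. It follows that $\phi$ is constant on a subset of one component of measure at least $\beta^2/(8|E|)$. On this subset the restrictions $f_v|_{B_{t_0}}$ coincide. For large $n$ this contradicts the choice of $V_n$.
\end{proof}

\begin{theorem}\label{th:etale}
Let $G$ be a Hausdorff \'etale groupoid of class $C^2$ over a Riemannian manifold $T$. Let $K\subset G$ be compact and $0<\lambda\le1$. Then there is $c>0$ such that every $\lambda$-expander $V\subset G_u$ with steps in $K$ has a subset $W$, with $\mu(W)\ge c$, having the following property. For all $v,w\in W$, the arrow $wv^{-1}$ extends to a continuous section of $s$ over $B(r(v),c)$ which induces the identity map.

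In particular, if $G$ is effective, then some vertex of $V$ has measure at least $c$.
\end{theorem}
\begin{proof}
Multiplying $V$ on the right by the inverse of one of its elements, we may assume that $u\in r(K)$. Cover $r(K)$ by finitely many coordinate patches, identify their disjoint union with an open set $T'\subset\R^q$, and pull $G$ back to $T'$. Lift $u$, and each point $r(v)$, to a fixed compact subset of $T'$ whose image contains $r(K)$. This lifts $V$ to an expander with steps in a fixed compact set. So we may assume that $T$ is open in $\R^q$.

Now apply Propositions~\ref{prop:charts} and \ref{prop:atom}. We obtain $c'>0$, independent of $V$, and a set $W$ of measure at least $c'/2$ on which the maps $f_v|_{B_{c'}}$ coincide. By Proposition~\ref{prop:charts}(ii), for $v,w\in W$ the arrow $wv^{-1}$ extends to a section over $f_v(B_{c'})$ inducing the identity. Since $\cC$ is compact, $f_v(B_{c'})$ contains a ball of definite radius about $r(v)$.
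\end{proof}

We come to the two main theorems. If $G$ is the holonomy groupoid of a foliation, then $G_u$ is the holonomy cover of the leaf through $u$. We give it the metric lifted from a Riemannian metric on the manifold.

\begin{theorem}\label{th:fol}
Let $(M,\mathcal F)$ be a compact $C^2$ foliated manifold, without boundary, whose holonomy groupoid is Hausdorff. Then no expander sequence embeds weakly in the family of holonomy covers of the leaves.

More precisely, there is $R>0$ such that for all $\lambda$ and $l$ there is $c>0$ with the following property. Every map from a $\lambda$-expander to a holonomy cover which sends the ends of each edge to points at distance at most $l$ sends some set of measure at least $c$ into a ball of radius $R$.
\end{theorem}
\begin{proof}
In codimension $0$ the holonomy covers are the components of $M$, and there is nothing to prove. Otherwise, let $T$ be the disjoint union of the transversals of a finite regular foliated atlas. There are a compact set $T_0\subset T$ and $R>0$ such that every point of $M$ is joined to $T_0$ by a leafwise path of length less than $R$. The reduction $G_T$ of the holonomy groupoid to $T$ is an effective Hausdorff \'etale groupoid of class $C^2$.

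Each holonomy cover is isometric to $G_u$ for some $u\in T_0$. Given a map of an expander into $G_u$, move each point of the image by less than $R$ so that its range lies in $T_0$. The new image is a $\lambda$-expander in $(G_T)_u$. Its steps are holonomy classes of paths of length at most $l+2R$ with ends in $T_0$. These lie in a compact subset of $G_T$ depending only on $l$. Now apply the last part of Theorem~\ref{th:etale}.
\end{proof}

A faithful group action need not have a Hausdorff groupoid of germs, but its transformation groupoid is always Hausdorff. This is why Theorem~\ref{th:etale} allows groupoids which are not effective.

\begin{theorem}\label{th:group}
Let $S$ be a finite set of $C^2$ diffeomorphisms of a closed manifold $M$, let $\Gamma$ be the group which it generates, and let $0<\lambda\le1$. There is $c>0$ such that every $\lambda$-expander $V\subset\Gamma$ with steps in $S$ has a vertex of measure at least $c$. In particular, no expander sequence embeds weakly in $\Gamma$.
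\end{theorem}
\begin{proof}
We may assume that $M$ has positive dimension and that $\id\in S$. Apply Theorem~\ref{th:etale} to $\Gamma\ltimes M$ with $K=S\times M$, obtaining a constant $c_0$. For each $x\in M$ we get a set $W_x\subset V$, with $\mu(W_x)\ge c_0$, and an open set $U_x\ni x$. All $v\in W_x$ agree on $U_x$, and $vU_x=B(vx,c_0)$ for these $v$.

Choose points $x_1,x_2,\dots$, with $x_j\notin\bigcup_{i<j}U_{x_i}$, for as long as possible. If $i<j$ and $v\in W_{x_i}$, then $vx_i$ and $vx_j$ are at distance at least $c_0$. So each $v$ belongs to at most $N_0$ of the sets $W_{x_i}$, where $N_0$ bounds the size of a $c_0$-separated subset of $M$. Therefore the process stops after at most $N=\lceil N_0/c_0\rceil$ steps, and then the $U_{x_i}$ cover $M$.

By \eqref{eq:exp}, adding to a set $E\subset V$ all its neighbors increases its measure by at least $\lambda\mu(E)\mu(E^c)$. So there is $R$, depending only on $\lambda,c_0,N$, such that the $R$-neighborhood of each $W_{x_i}$ in $V$ has measure at least $1-1/(2N)$. On this neighborhood, $v|_{U_{x_i}}$ takes at most $|S|^R$ values. The intersection of these neighborhoods thus has measure at least $1/2$ and contains at most $|S|^{RN}$ diffeomorphisms. Take $c=|S|^{-RN}/2$.

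The last assertion follows by applying the first to the balls of a word metric.
\end{proof}

We now give the consequence for operator algebras. The passage from rank one projections to weighted expanders is an idea of Li, \v Spakula and Zhang (\cite{LSZ}), and we include the short argument. An operator on $\ell^2(G_u)$ is \emph{supported in $K$} if its $(w,v)$ entry vanishes unless $wv^{-1}\in K$.

\begin{corollary}\label{cor:ghost}
Let $G$ be an effective Hausdorff \'etale groupoid of class $C^2$, and let $K\subset G$ be compact. There is $c>0$ such that, for all $u$, every rank one projection on $\ell^2(G_u)$ lying within $1/100$ of an operator supported in $K$ has a diagonal entry at least $c$.

In particular, if $p\in C^*_{red}(G)$ acts on each of a sequence of spaces $\ell^2(G_{u_n})$ as a rank one projection, then the largest matrix entries of these projections do not tend to $0$.
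\end{corollary}
\begin{proof}
Enlarge $K$ so that it is symmetric and contains the units $r(K)$. Let $D$ bound the cardinalities of the sets $K\cap G_z$. Let $X$ be the approximating operator, whose entries have modulus at most $2$. The given projection is a limit of projections onto finitely supported vectors. So it suffices to treat the projection onto a unit vector $\xi$ with finite support $V$, at distance less than $1/50$ from $X$.

Put $\mu=|\xi|^2$. Put $m_0(v,w)=\min(\mu(v),\mu(w))/D$ if $wv^{-1}\in K$, and $m_0(v,w)=0$ otherwise. The marginal of $m_0$ is at most $\mu$. If $1/10\le\mu(E)\le9/10$, then by the Cauchy--Schwarz inequality,
\[ \tfrac7{100}\le|\langle X1_E\xi,1_{E^c}\xi\rangle|\le2\!\!\sum_{\substack{v\in E,\,w\notin E\\ wv^{-1}\in K}}\!\!\sqrt{\mu(v)\mu(w)}\le2D\sqrt{2\,m_0(E\times E^c)} .\]
So $m_0(E\times E^c)\ge\lambda$ for such $E$, where $\lambda>0$ depends only on $D$.

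Let $E_0$ be a maximal subset of $V$ with $\mu(E_0)\le2/3$ and $m_0(E_0\times E_0^c)\le\lambda\mu(E_0)$. Then $\mu(E_0)<1/10$. By maximality, $W=V\setminus E_0$ satisfies \eqref{eq:sub} for $m_0$, with $\lambda'=\lambda$. So either $W$ is a single point, or it is a $\lambda$-expander with steps in $K$, and Theorem~\ref{th:etale} applies. For the last assertion, approximate $p$ by an element of $C_c(G)$.
\end{proof}

Lastly, we consider Gromov's random groups (\cite{Gromov}). Let $\Theta_n$ be an expander sequence of $d$-regular graphs, $d\ge3$, with girth tending to infinity and $\sum_n|\Theta_n|^{-1}<\infty$. Fix a finitely generated free group $\mathbb F$ and an integer $j\ge1$. Label each edge independently by a uniformly random word of length $j$ in the generators and their inverses, the reversed edge receiving the inverse word. Let $\Gamma$ be the quotient of $\mathbb F$ by the products of the labels along closed paths. For suitable choices of the data, $\Gamma$ is infinite with high probability (\cite{Gromov,AD}). The comparison of random walks in the next proof is that of Gromov and Silberman (\cite{Gromov,Sil}).

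\begin{corollary}\label{cor:random}
Almost surely, every homomorphism from $\Gamma$ to the group of $C^2$ diffeomorphisms of any closed manifold has finite image.
\end{corollary}
\begin{proof}
Let $\varkappa$ be the uniform measure on the generators of $\mathbb F$ and their inverses. Let $\nu_{n,t}$ be the law in $\mathbb F$ of the product of the labels along a stationary $t$-step walk on $\Theta_n$. When the girth exceeds $2t$, its expectation over labelings is
\[ \nu_t=\sum_i\operatorname{Prob}(d_t=i)\,\varkappa^{*ij}, \]
where $d_t$ is the distance traveled in $t$ steps by simple random walk on the $d$-regular tree. Each value of $\nu_{n,t}$ is an average, over the starting vertex, of bounded variables depending only on the labels within distance $t$. So its variance is $O(|\Theta_n|^{-1})$. By the Borel--Cantelli lemma, almost surely $\nu_{n,t}\to\nu_t$ for every $t$. Fix a labeling for which this holds.

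Let $\Gamma'$ be the image of a homomorphism as in the statement, and let $H$ be the kernel of $\mathbb F\to\Gamma'$. The labels define maps $\Theta_n\to\Gamma'$ with steps in a fixed finite set. By Theorem~\ref{th:group}, each has a fiber of measure at least $c>0$. For even $t$ the operator $P^t$ is positive semidefinite, so both ends of the walk lie in this fiber with probability at least $c^2$. Hence $\nu_{n,t}(H)\ge c^2$, and so $\nu_t(H)\ge c^2$ for all even $t$. But $d_t\to\infty$ in probability, and $\varkappa^{*i}(H)\to0$ if $\Gamma'$ is infinite. So $\Gamma'$ is finite.
\end{proof}

\section{Comments and examples}

\noindent
{\bf (1) Continuous family groupoids}\\

Theorem~\ref{th:fol} fails for the foliated spaces of \cite{MS}, whose holonomy groupoids are among the main examples in \cite{Paterson}. Let $\Gamma$ be a finitely generated group containing an expander (\cite{Gromov,Osajda}), and let $N$ be a closed surface whose fundamental group maps onto $\Gamma$. The Bernoulli action on $\{0,1\}^\Gamma$ is topologically free. So its suspension over $N$ is a compact foliated space with Hausdorff holonomy groupoid. Every holonomy cover is the $\Gamma$-cover of $N$, and contains the expander. Thus, although the analytic index is constructed in the same way for continuous family groupoids and for smooth ones, the two kinds of holonomy groupoid differ in their large scale geometry.\\

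\noindent
{\bf (2) Compact leaves}\\

Consider a smooth foliation of a closed manifold whose holonomy groupoid is Hausdorff, for example a real analytic one. Suppose that a sequence of holonomy covers are compact, with volumes tending to infinity. Then their first non-zero Laplace eigenvalues tend to $0$. Otherwise, by the usual discretization (\cite{Brooks}), the nerves of their covers by plaques would have a subsequence of expanders, contrary to Theorem~\ref{th:fol}.

One cannot replace holonomy covers by leaves. The group $SL_2(\Z)$ acts analytically on the $2$-torus, and by Selberg's theorem its orbits of points of prime order form an expander sequence (\cite{Lub}). They give compact leaves in a suspension of this action, but these leaves have infinite holonomy groups.\\

\noindent
{\bf (3) The hypotheses}\\

The Hausdorff condition and the second derivatives are used only in Proposition~\ref{prop:charts}. Proposition~\ref{prop:atom} is a statement about $C^1$ maps. We do not know whether Theorem~\ref{th:fol} holds without the Hausdorff condition, and our proof does not cover the class $C^1$. Since \S 4 argues by compactness, it gives no estimate for the constants $c$. The appeal to \cite{GHW} is natural: Theorem~\ref{th:group} includes the fact that a dense finitely generated subgroup of $SO(3)$ contains no expander, although such a subgroup can act on $SO(3)$ with a spectral gap.\\

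\noindent
{\bf (4) The Baum--Connes conjecture}\\

Counterexamples to the conjecture for discrete groups, without coefficients, have recently been given in \cite{OA1,OA2}.A faithful, topologically free action of a counterexample with a fixed point would transfer the failure to a Hausdorff foliation, by suspension. Theorem~\ref{th:group} shows that this cannot be done in class $C^2$ with any group containing a weakly embedded expander.

On the other hand, a space without weakly embedded expanders need not embed uniformly in Hilbert space (\cite{AT}). So our theorems do not by themselves bring holonomy groupoids within the scope of the results of Tu (\cite{Tu1,Tu2}). They also say nothing about Lie groupoids whose isotropy is not discrete. What they show is that a smooth Hausdorff foliation violating Connes's conjecture, if there is one, must do so without containing an expander.

\end{document}
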